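\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{prop2}{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Spin}{\mathbf{Spin}}
\renewcommand{\O}{\mathbf{O}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\aff}{\mathbf{A}}
\newcommand{\Mu}{\boldsymbol{\mu}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\Inv}{\mathit{Inv}}
\newcommand{\norm}{\mathrm{norm}}
\newcommand{\cores}{\mathrm{cor}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

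\title{Cohomological invariants of spin groups in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guillot's exact sequences relate the mod $2$ cohomological invariants of
orthogonal and spin groups in three consecutive dimensions, over fields of
characteristic not $2$. We establish such sequences in characteristic $2$,
and there we finish the computation: we give a basis for the invariants of
$\Spin_n$ for every $n$, and we find the image of the residue map.

The quasi-split spin groups are treated as well. Over a perfect field of
characteristic $2$ this accounts for every quadratic form.
\end{abstract}

\section{Introduction}

{\em Throughout, $k$ is a field of characteristic $2$, and every field is an
extension of $k$. For $j\ge 0$ we let $H^{j+1}(K)$ stand for Kato's group
$H^{j+1}(K,\Z/2(j))$, and $H^*(K)$ for the sum of these groups. It is a module
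over the mod $2$ Milnor ring $\K(K)=K^M_*(K)/2$. We abbreviate $\K(k)$ to
$\K$.}

\subsection{Cohomological invariants}

Let $G$ be an affine group scheme of finite type over $k$. A {\em
cohomological invariant} of $G$ is a natural transformation
$$a: H^1(-,G)\to H^*(-)$$
of functors on fields, torsors being taken in the flat topology. The
invariants form a graded $\K$-module
$$\Inv(G)=H^*(k)\oplus \Inv(G)_\norm ,$$
where the first summand consists of the constants and the second of the {\em
normalised} invariants, which vanish on the trivial torsor. The standard
reference is \cite{GMS}.

\subsection{Earlier work}

Over a field of characteristic different from $2$, Guillot \cite{Gu}
stratified the standard representation to obtain an exact sequence
$$0\to \Inv(\Spin_{2m})\to \Inv(\Z/2\times\Spin_{2m-1})
\stackrel{r}{\longrightarrow}\Inv(\Spin_{2m-2}),$$
together with analogues for the orthogonal and special orthogonal groups. He
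showed that the image of $r$ contains the invariants restricted from
$\Spin_{2m}$, but did not determine it. In those characteristics, computations
for $n\le 12$ can be found in Garibaldi's memoir \cite{Ga}, which builds on
work of Rost, and for $n=14$ in Rigby's paper \cite{Ri}.

Guillot's proof depends on homotopy invariance, which fails for $H^*$ in
characteristic $2$. Totaro \cite{To1} nevertheless computed the invariants of
$\O_n$ and $\SO_n$ in this characteristic. There are very few: for $\O_{2m}$
they are generated by the Arf and Clifford invariants. He points out that the
invariants of the spin groups are not known. What has been available is the
Rost invariant, which accounts for degree $3$ by a theorem of Merkurjev
\cite{GMS}, and some invariants of degrees $4$ and $5$ for $7\le n\le 10$,
constructed in \cite{To2}.

\subsection{Results}

Our first result removes the restriction on the characteristic from Guillot's
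sequences in even dimension, and identifies the image of $r$ for spin groups in
the new case (\ref{thm:exact} and \ref{coro:onto} in the text).

\begin{thmA}
Let $m\ge 2$. There are exact sequences
$$\begin{array}{l}
0\to \Inv(\O_{2m})\to \Inv(\Z/2\times\O_{2m-1})
 \stackrel{r}{\longrightarrow}\Inv(\O_{2m-2}),\\[2pt]
0\to \Inv(\SO_{2m})\to \Inv(\Mu_2\times\SO_{2m-1})
 \stackrel{r}{\longrightarrow}\Inv(\SO_{2m-2}),\\[2pt]
0\to \Inv(\Spin_{2m})\to \Inv(\Mu_2\times\Spin_{2m-1})
 \stackrel{r}{\longrightarrow}\Inv(\Spin_{2m-2}).
\end{array}$$
In each of them the image of $r$ contains the invariants restricted from
dimension $2m$. In the third, $r$ is surjective unless $2m=12$, and in that
case its cokernel is a free $\K$-module of rank one.
\end{thmA}

The last assertion comes from a complete computation (\ref{thm:odd} and
\ref{thm:even}).

\begin{thmB}
The $\K$-module $\Inv(\Spin_n)_\norm$ is zero for $2\le n\le 6$. For $n\ge 7$
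it is free with the following basis, in which subscripts are degrees and $e_3$
is the Rost invariant.
$$\begin{array}{l|l}
n=7 & e_3,\ g_4\\
n=8 & e_3,\ g_4^+,\ g_4^-,\ h_5\\
n=10 & e_3,\ f_4\\ \hline
n=2m+1\ge 9 & e_3,\ f_m,\ g_{m+1}\\
n=2m\ge 12,\ m \textrm{ even} & e_3,\ f_{m-1},\ g_m^+,\ g_m^-,\ h_{m+1}\\
n=2m\ge 14,\ m \textrm{ odd} & e_3
\end{array}$$
\end{thmB}

So the spin groups, unlike the orthogonal groups, have generators of
arbitrarily large degree. These all have the same source: the spin
representation carries a quadratic form, and each twist of this form is
similar to a Pfister form.

In theorem \ref{thm:qs} we compute the invariants of the quasi-split spin
groups over any $k$. For a perfect field the outcome is as follows.

\begin{thmC}
Let $k$ be perfect, and let $q$ be a nondegenerate quadratic form over $k$ of
dimension $n\ge 3$. Either $\Spin(q)$ is split, or $n=2m$ and the restriction
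map $\Inv(\Spin_{2m+1})\to\Inv(\Spin(q))$ is an isomorphism.
\end{thmC}

Over an imperfect field our results cover every $q$ whose even Clifford algebra
is split over its centre (remark \ref{rmk:twist}). We do not compute the
invariants for the other forms.

\subsection{Organization of the paper}

Section \ref{sec:kato} collects the facts that we need about $H^*$. Homotopy
invariance survives for classes which die over a separable closure of the
field of constants, and this is enough to run the stratification method in
section \ref{sec:strat}.

In section \ref{sec:spinors} we parametrize the forms with split Clifford
algebra by an affine space, and we construct $f_m$ and $g_{m+1}$. In section
\ref{sec:comp} we show that invariants are additive in the parameters, which
settles the case of odd $n$. The exact sequence then gives the case of even
$n$. Section \ref{sec:qs} deals with quasi-split groups, and section
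\ref{sec:coeff} with other coefficients.

\smallskip
\noindent{\em Notations \& Conventions.} The groups $\O_n$, $\SO_n$, $\Spin_n$
are split, and $\SO_n$ is smooth and connected; thus
$\O_{2m-1}=\Mu_2\times\SO_{2m-1}$. A torsor and the torsor which it induces
under a larger group are denoted by the same letter. We write $K_s$ for a
separable closure of $K$, and $\wp(c)=c^2+c$.

For quadratic forms we refer to \cite{EKM}. The polar form of $q$ is
$\mathfrak b_q$, and $q$ is {\em nonsingular} if $\mathfrak b_q$ is
nondegenerate. We write $[a,b]$ for $ax^2+xy+by^2$ and $\hyp$ for $[0,0]$.
Before a sign $\otimes$, the symbols $\qf{b_1,\dots,b_m}$ and
$\pf{b_1,\dots,b_m}$ denote diagonal and Pfister bilinear forms, while the
summand $\qf 1$ in $\qf1\perp q$ is the quadratic form $x^2$. We use freely the
isometries
$$[b,a]\cong b[1,ab],\qquad c[1,c]\cong[1,c],\qquad
\qf1\perp[1,c]\cong\qf1\perp\hyp\qquad(b,c\ne0).$$

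\section{Kato's cohomology groups}\label{sec:kato}

\subsection{Basic properties}\label{sub:basic}

The group $H^{j+1}(K)$ is generated by the symbols $[c)\{b_1,\dots,b_j\}$ with
$c\in K/\wp(K)$ and $b_i\in K^\times$. In particular $H^*(K_s)=0$. The ring
$\K(K)$ is commutative, and $\{b,b\}=0$. We shall rely on the following
results.

\begin{enumerate}
\item (Kato \cite{Ka}.) There are homomorphisms $e_n:I^n_q(K)\to H^n(K)$, with
kernel $I_q^{n+1}(K)$, which send $\pf{b_1,\dots,b_{n-1}}\otimes[1,c]$ to
$[c)\{b_1,\dots,b_{n-1}\}$. The Arf and Clifford invariants of nonsingular forms
are additive, with values $[c)$ and $[c)\{b\}$ on $b[1,c]$. Both vanish exactly
on $I^3_q(K)$.

\item (\cite{Iz}, \cite[\S2]{To1}.) Consider a discretely valued field with
uniformizer $t$. The {\em unramified} classes are the sums of symbols with $c$
integral and the $b_i$ units. The {\em tame} classes are the classes $x+\{t\}y$
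with $x,y$ unramified. A class killed by a finite extension which is \'etale
over the valuation ring is tame. The residue $\partial(x+\{t\}y)=\bar y$ is well
defined, and a tame class is unramified if and only if its residue is zero.

\item (\cite[Theorem 4.5]{Iz}, \cite[\S2]{To1}.) The map $H^*(K)\to H^*(K(t))$
is injective. Its image consists of the classes which are unramified at all
closed points of $\aff^1_K$ and tame at infinity.

\item (\cite{GS}, \cite[Theorem A and Appendix A]{BM}.) Let $X$ be a smooth
irreducible variety over an infinite field $K$. An element of $H^*(K(X))$ which
is unramified at all points of codimension $1$ is a section of the Zariski
sheaf associated with $H^*$. We call it a {\em class on $X$}. It can be pulled
back to other smooth varieties, and it has a value at every point. If
$a\in\Inv(G)$ and $\xi$ is a $G$-torsor over $X$, then $a(\xi_{K(X)})$ is a
class on $X$, and its value at $x$ is $a(\xi_x)$.

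\item (Totaro \cite{To1}.) We have $\Inv(\Mu_2\times G)=\Inv(G)\oplus
\{t\}\Inv(G)$, where $t\in K^\times/K^{\times2}$ is the $\Mu_2$-torsor. Every
invariant of $\Z/2\times\Mu_2^s$ can be written uniquely as
$$(c,b_1,\dots,b_s)\mapsto\sum_{I\subset\{1,\dots,s\}}
\bigl(y_I+\lambda_I[c)\bigr)\prod_{i\in I}\{b_i\},
\qquad y_I\in H^*(k),\ \lambda_I\in\K.$$

\item If $L=k(\wp^{-1}d)$ is a quadratic field extension, the sequence
$$0\to\K\to\K(L)\stackrel{\cores}{\longrightarrow}\K
\stackrel{[d)}{\longrightarrow}H^*(k)\to H^*(L)$$
is exact. Indeed $\K$ and $H^*(k)$ are the groups $H^0$ and $H^1$ of the Galois
module $\K(k_s)$ \cite[\S1]{To1}, and this is the usual sequence for a subgroup
of index $2$.
\end{enumerate}

By (3), an identity in $H^*(K)$ may be checked over $K(t)$. Thus the assumption
in (4) that $K$ is infinite will be harmless, and we make it without comment.

\subsection{A substitute for homotopy invariance}

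\begin{lem}\label{lem:homotopy}
Let $X$ be an affine space or $\Gm$ over $K$, and let $\alpha$ be a class on $X$
which vanishes in $H^*(K_s(X))$. In the first case, $\alpha$ has the same value
at all $K$-points. In the second, $\alpha=\alpha_0+\{t\}\alpha_1$ with
$\alpha_0,\alpha_1\in H^*(K)$.
\end{lem}

\begin{proof}
The class dies in $K'(X)$ for some finite separable extension $K'/K$, so it is
tame at every discrete valuation which is trivial on $K$. For $X=\aff^1$ we
apply (3). For a larger affine space we restrict $\alpha$ to the line through
two given points. For $\Gm$, let $\alpha_1$ be the residue at $0$, and apply (3)
to $\alpha-\{t\}\alpha_1$.
\end{proof}

Let $G$ be smooth, and let $z:\Mu_4\to G$ be a homomorphism whose image is
central and lies in a split torus. A unit $t$ defines a $\Mu_4$-torsor, by which
we can twist a $G$-torsor $\xi$. We call the result $t*\xi$.

\begin{lem}\label{lem:twist}
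For each $a\in\Inv(G)$ there is a unique $a_z\in\Inv(G)$ such that
$a(t*\xi)=a(\xi)+\{t\}a_z(\xi)$ for all $t$ and $\xi$.
\end{lem}

\begin{proof}
Given $\xi$ over $K$, regard $t*\xi$ as a torsor over $\Gm$. Over $K_s(t)$ it
comes from a split torus, so it is trivial, and $a(t*\xi)$ dies there. Let
$a_z(\xi)$ be the residue of this class at $0$; there is no other choice. Now
apply lemma \ref{lem:homotopy}, and evaluate at $t=1$ to find $\alpha_0$.
\end{proof}

\subsection{Invariants of forms}

Let $q_0$ be a form of dimension at least $3$ which is either
$\qf1\perp\hyp^m$ or $[1,d]\perp\hyp^{m-1}$, and let $G=\Spin(q_0)$. A
$G$-torsor $\xi$ defines a quadratic form $q_\xi$. We call the forms so
obtained {\em admissible}. The connecting map $H^1(K,\SO(q_0))\to H^2(K,\Mu_2)$
is given by the Clifford algebra. Therefore the admissible forms are
\begin{itemize}
\item in odd dimension, the forms $\qf1\perp q$ with $q$ nonsingular and $C(q)$
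split;
\item in even dimension, the nonsingular forms $q$ with Arf invariant $d$ and
$C(q)$ split.
\end{itemize}

Write $\xi\cdot s$ for the twist of $\xi$ by $s\in K^\times$ through the kernel
$\Mu_2$ of $G\to\SO(q_0)$. This kernel lies in $\Spin(\hyp)=\Gm$, so lemma
\ref{lem:twist} attaches to each $a\in\Inv(G)$ a {\em derivative}
$a'\in\Inv(G)$, with
$$a(\xi\cdot s)=a(\xi)+\{s\}a'(\xi).$$

\begin{lem}\label{lem:forms}
{\rm(i)} We have $a''=0$, and $a'(\xi)=0$ whenever $q_\xi$ is isotropic.

{\rm(ii)} We have $a'=0$ if and only if $a(\xi)$ depends only on $q_\xi$. We
then write $a(q_\xi)$ for $a(\xi)$.

{\rm(iii)} Suppose that $a'=0$, and let $q_t$ be a nondegenerate form over
$K[t]$ which is admissible over $K(t)$. Then $a(q_t)$ is a class on $\aff^1_K$,
and its value at $c\in K$ is $a(q_c)$.
\end{lem}

\begin{proof}
(i) Expanding $a(\xi\cdot st)$ in two ways gives $\{s,t\}a''(\xi)=0$ over
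$K(s,t)$, so $a''(\xi)=0$. If $q_\xi$ is isotropic then every scalar is a spinor
norm, so $\xi\cdot s\cong\xi$ over $K(s)$, and $a'(\xi)=0$.

(ii) An $\SO(q_0)$-torsor over a field is determined by its form, and
$K^\times$ acts transitively on the isomorphism classes of its lifts to $G$.

(iii) The form $q_t$ comes from an $\SO(q_0)$-torsor over $\aff^1_K$, since it
does so generically and $K[t]$ is normal. The obstruction to lifting this
torsor to $G$ lies in $H^2(\aff^1_K,\Mu_2)\subset\mathrm{Br}(K(t))$, so it is
zero. Now use (4).
\end{proof}

\section{The stratification method}\label{sec:strat}

\subsection{The exact sequences}\label{sub:exact}

Let $m\ge2$ and let $V=\hyp^{m-1}\perp\hyp$. Let $\varepsilon,\varepsilon'$ be a
hyperbolic pair spanning the last summand, and put $e=\varepsilon+\varepsilon'$.
Let $G$ be one of $\O_{2m}$, $\SO_{2m}$, $\Spin_{2m}$. The quadric of vectors of
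norm $1$ is $G/G_1$, where the stabilizer $G_1$ of $e$ is respectively
$$\Z/2\times\SO_{2m-1},\qquad \SO_{2m-1},\qquad\Spin_{2m-1}.$$
In the first case $\Z/2$ is generated by the reflection along $e$, and
$\Mu_2\times G_1=\Z/2\times\O_{2m-1}$. The variety of hyperbolic pairs is
$G/G_2$, where $G_2$ is respectively $\O_{2m-2}$, $\SO_{2m-2}$, $\Spin_{2m-2}$.

\begin{thm}\label{thm:exact}
There is an exact sequence of $\K$-modules
$$0\to\Inv(G)\stackrel{j}{\longrightarrow}\Inv(\Mu_2\times G_1)
\stackrel{r}{\longrightarrow}\Inv(G_2),$$
in which $r$ lowers degrees by one. For $a\in\Inv(G)$, the invariant
$r(\{t\}j(a))$ is the restriction of $a$ to $G_2$.
\end{thm}

\begin{proof}
We use the same strata as \cite{Gu}.

\smallskip
\noindent{\em Step 1.} Choose a central homomorphism $z:\Mu_4\to G$ such that
$z(x)$ acts on $V$ as the scalar $x^2$. For $\Spin_{2m}$ this is possible because
the centre is $\Mu_4$ or $\Mu_2\times\Mu_2$ and acts on $V$ by a character of
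order $2$. If $(V_\xi,q_\xi)$ is the quadratic space attached to $\xi$, then
that of $t*\xi$ is $(V_\xi,tq_\xi)$. For a $G_1$-torsor $\eta$ we put
$$j(a)(t,\eta)=a(t*\eta)=a(\eta)+\{t\}a_z(\eta).$$

Let $v\in V_\xi$ be a vector such that $t=q_\xi(v)$ is a unit. It has norm $1$
for $t^{-1}*\xi$, so it reduces this torsor to a $G_1$-torsor $\eta(\xi,v)$. For
$\alpha\in\Inv(\Mu_2\times G_1)$ we set
$$\alpha[\xi,v]=\alpha\bigl(q_\xi(v),\eta(\xi,v)\bigr).$$
Then $j(a)[\xi,v]=a(\xi)$, so $j$ is injective. Note also that
$\alpha[t*\eta,e]=\alpha(t,\eta)$.

\smallskip
\noindent{\em Step 2.} We claim that $\alpha[\xi,v]=0$ when $\xi$ is the trivial
torsor over a field $E\supset k_s$.

The torsor $t^{-1}*\xi$ is then trivial. Moreover $G(E)$ is transitive on the
vectors of norm $1$. For $\O_{2m}$ this is Witt's theorem. It follows for
$\SO_{2m}$ because the reflection along $e$ fixes $e$, and for $\Spin_{2m}$
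because the spinor norm is surjective on $\SO_{2m-1}(E)$. Hence $\eta(\xi,v)$ is
trivial. By (5), $\alpha[\xi,v]=y_0+\{t\}y_1$ with $y_0,y_1\in H^*(k)$, and these
classes die in $k_s$.

\smallskip
\noindent{\em Step 3.} Let $\zeta$ be a $G_2$-torsor over $K$, and let $t$ be an
indeterminate. The vector $\varepsilon+t\varepsilon'$ has norm $t$. By step 2,
the class $\alpha[\zeta,\varepsilon+t\varepsilon']$ dies in $K_s(t)$, so it is
tame. We may therefore define
\begin{equation}\label{eq:r}
r(\alpha)(\zeta)=\partial_{t=0}\,\alpha[\zeta,\varepsilon+t\varepsilon'].
\end{equation}
This is natural in $K$. For $\alpha=j(a)$ we are taking the residue of
$a(\zeta)$, which is $0$. For $\alpha=\{t\}j(a)$ we are taking that of
$\{t\}a(\zeta)$, which is $a(\zeta)$.

\smallskip
\noindent{\em Step 4.} Suppose that $r(\alpha)=0$, and let $\xi$ be a $G$-torsor
over $K$. Let $v$ be the generic point of $V_\xi$, and let $C$ be the cone
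$q_\xi=0$, an integral divisor. By (4) and (5), $\alpha[\xi,v]$ is a class on
$V_\xi-C$. By step 2 it dies in $K_s(V_\xi)$, so it is tame along $C$.

Put $E=K(C)$, and complete the generic point $v_0$ of $C$ to a hyperbolic pair
$v_0,v_0'$ over $E$. This reduces $\xi_E$ to a $G_2$-torsor $\zeta$. The line
$t\mapsto v_0+tv_0'$ defines a local homomorphism from the local ring of $V_\xi$
along $C$ to $E[t]_{(t)}$. It sends the uniformizer $q_\xi$ to $t$, and is the
identity on residue fields. So the residue of $\alpha[\xi,v]$ along $C$ is
$r(\alpha)(\zeta)=0$.

Thus $\alpha[\xi,v]$ is a class on the whole of $V_\xi$. By lemma
\ref{lem:homotopy}, the element $a(\xi)=\alpha[\xi,w]$ is independent of the
anisotropic $K$-rational vector $w$. This defines an invariant $a$, and
$j(a)=\alpha$ by the last formula of step 1.
\end{proof}

\section{Spinors}\label{sec:spinors}

\subsection{Forms with split Clifford algebra}

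In characteristic $2$ the Clifford relations include those of a Weyl algebra,
so a simple module can be described by a flat connection, as in Cartier's
theory. For $b=(b_1,\dots,b_m)\in K^m$ let
$$R_b=K[x_1,\dots,x_m]/(x_1^2-b_1,\dots,x_m^2-b_m).$$
A basis is given by the monomials $x^S=\prod_{i\in S}x_i$, for
$S\subset\{1,\dots,m\}$; we define $b^S$ likewise. If $u=\sum u_Sx^S$ then
$u^2=\sum u_S^2b^S$ lies in $K$. Every element is thus invertible or nilpotent,
and $R_b$ is local. The derivations $\partial_i=\partial/\partial x_i$ are well
defined on $R_b$, they commute, and $\partial_i^2=0$.

Given $P\in R_b$, consider the operators $x_i$ and
$y_i=\partial_i+\partial_iP$ on $R_b$. They satisfy
$$x_i^2=b_i,\quad y_i^2=(\partial_iP)^2,\quad [x_i,x_j]=[y_i,y_j]=0,\quad
[x_i,y_j]=\delta_{ij}.$$
So $R_b$ is a module of dimension $2^m$ over the Clifford algebra of
$$q(b,P)=[b_1,(\partial_1P)^2]\perp\dots\perp[b_m,(\partial_mP)^2],$$
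and this algebra is therefore split. The converse holds.

\begin{prop}\label{prop:model}
Let $q$ be a nonsingular form with symplectic basis $X_i,Y_i$ $(1\le i\le m)$,
let $b_i=q(X_i)$, and let $N$ be a $C(q)$-module of dimension $2^m$. There are
$P\in R_b$, scalars $c_i$, and an isomorphism $N\cong R_b$ under which $X_i$ acts
as $x_i$ and $Y_i+c_iX_i$ acts as $y_i$. In particular $q\cong q(b,P)$.
\end{prop}

\begin{proof}
The $X_i$ generate a copy of $R_b$, over which $C(q)$ is a free left module. As
$C(q)\cong N^{2^m}$, the $R_b$-module $N$ is projective. Hence it is free, of rank
one for reasons of dimension, and we identify it with $R_b$.

The operator $Y_i-\partial_i$ commutes with $R_b$, so it is the multiplication by
some $\omega_i\in R_b$. The relations $[Y_i,Y_j]=0$ say that the form
$\sum\omega_i\,dx_i$ is closed. The de Rham complex of $R_b$ over $K$ is the
tensor product of the complexes $K\oplus Kx_i\to K\,dx_i\oplus Kx_i\,dx_i$, so its
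$H^1$ is spanned by the $x_i\,dx_i$. Therefore $\omega_i=\partial_iP+c_ix_i$ for
suitable $P$ and $c_i$.
\end{proof}

When $P$ is a monomial, and $b_i\ne0$ for $i\in S$, we find
\begin{equation}\label{eq:monomial}
q(b,px^S)\cong\qf{b_i}_{i\in S}\otimes[1,p^2b^S]\perp\hyp^{m-|S|}.
\end{equation}
If $p\ne0$, then $b^S$ is a similarity factor of the binary form $[1,p^2b^S]$.
Keeping that form fixed, we can divide one of the $b_i$ by $b^S$, and so {\em
arrange that the bilinear form in \eqref{eq:monomial} has determinant $1$}.

\subsection{The spinor form}\label{sub:spinorform}

Let $m\ge3$, and let $V=Ke\perp W$ be the form $\qf1\perp q(0,0)$ of dimension
$2m+1$. The element $e$ is central in $C(V)$, and $C_0(V)\cong
C(V)/(e-1)=C(W)$. The module $N=R_0$ is the spin representation of
$\Spin_{2m+1}$. For any $b$, let $\tau:R_b\to K$ be the coefficient of
$x_1\cdots x_m$. Since $\tau\circ\partial_i=0$, the elements of $V$ are
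self-adjoint for the form $B(u,u')=\tau(uu')$ on $N$. Consequently
$\Spin_{2m+1}$ preserves $B$.

Twisting by a torsor $\xi$, we obtain a space $(V,q)$ acting on a space $N$ of
dimension $2^m$, with $e$ acting as $1$, and a nondegenerate bilinear form $B$ on
$N$ for which $V$ is self-adjoint. Choose a complement $W$ of $Ke$ and a
symplectic basis of $W$, and identify $N$ with $R_b$ by proposition
\ref{prop:model}. As the $x_i$ are self-adjoint, $B(u,u')=\ell(uu')$ for some
linear form $\ell$. As the $y_i$ are self-adjoint, $\ell\circ\partial_i=0$ for all
$i$. Thus
$$B(u,u')=\mu\,\tau(uu')\qquad\textrm{for some }\mu\in K^\times.$$
Replacing $X_i$ by $X_i+e$ if necessary, we can always make our choices so that
all $b_i$ are nonzero.

\begin{prop}\label{prop:pfister}
There is a quadratic form $Q$ on $N$ such that
$$B(xu,yu)=\mathfrak b_q(x,y)\,Q(u)\qquad(x,y\in V,\ u\in N).$$
Suppose that all $b_i$ are nonzero, and let $p=\tau(P)$. If $p=0$ then $Q$ is
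hyperbolic. Otherwise
$$Q\cong\mu p\,\pf{b_1,\dots,b_{m-1}}\otimes[1,p^2b_1\cdots b_m].$$
\end{prop}

\begin{proof}
Suppose that $\mathfrak b_q(x,y)=0$. We can then choose a symplectic basis such
that $x$ and $y$ lie in the span of $e,X_1,\dots,X_m$. In the corresponding
model, $B(xu,yu)=\mu u^2\tau(xy)=0$, because $xy$ has degree at most $2<m$. So for
each $u$, the bilinear form $(x,y)\mapsto B(xu,yu)$ vanishes wherever
$\mathfrak b_q$ does. It is therefore a scalar multiple of $\mathfrak b_q$, and
the scalar is $Q(u)$.

Write $S'$ for the complement of $S$. In any model we have
\begin{align*}
Q(u)=B(x_mu,y_mu)&=\mu\,\tau(u\cdot x_m\partial_mu)+\mu u^2\tau(x_m\partial_mP)\\
&=\mu\sum_{S\not\ni m}\bigl(pb^Su_S^2+u_Su_{S'}+pb^{S'}u_{S'}^2\bigr).
\end{align*}
For $p\ne0$ we conclude with the isometry $[pb^S,pb^{S'}]\cong
pb^S[1,p^2b_1\cdots b_m]$.
\end{proof}

\begin{rmk}
That the spin representation is orthogonal in characteristic $2$ is well known
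\cite{GN}. The appearance of a Pfister form is closely related to the theorem of
Becher and Dolphin on split, totally decomposable quadratic pairs \cite{BD}, and
to the work of Dolphin and Qu\'eguiner-Mathieu on the quadratic pair of a
Clifford algebra \cite{DQ}. What we need is the explicit formula.
\end{rmk}

The identity which defines $Q$ shows that, in the split case, $Q$ is invariant
under $\Spin_{2m+1}$, and that the form $Q_\xi$ of a torsor $\xi$ is its twist. By
the proposition $Q_\xi\cong s\pi$, where $\pi$ is an $m$-fold quadratic Pfister
form, possibly hyperbolic. A Pfister form is determined by its similarity class.
We obtain normalised invariants of $\Spin_{2m+1}$ by setting
$$f_m(\xi)=e_m(\pi),\qquad g_{m+1}(\xi)=e_{m+1}(\pi\perp Q_\xi)=\{s\}f_m(\xi).$$
Since $Q_{\xi\cdot t}\cong tQ_\xi$, we have $f_m'=0$ and $g_{m+1}'=f_m$.

For even $n$, the Rost invariant of $\Spin_n$ is $\xi\mapsto e_3(q_\xi)$. For odd
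$n$ we restrict it from $\Spin_{n+1}$; its value on $\qf1\perp q$ is then
$e_3(q\perp[1,\delta])$, where $\delta$ is the Arf invariant of $q$. We call all
these invariants $e_3$. They are compatible with restriction, and $e_3'=0$.

\begin{ex}\label{ex:psi}
Let $c\in K$, and let $b_1,\dots,b_m\in K^\times$ have a square product. The form
$$\psi(c;b)=\qf1\perp\qf{b_1,\dots,b_m}\otimes[1,c]$$
is admissible. Put $\beta_i=\{b_i\}$, and let $\sigma_j$ be the $j$-th elementary
symmetric function of the $\beta_i$. Then
\begin{equation}\label{eq:psi}
f_m(\psi(c;b))=[c)\beta_1\cdots\beta_{m-1},\qquad e_3(\psi(c;b))=[c)\sigma_2.
\end{equation}
To see this we may assume that $c\ne0$ and $b_1\cdots b_m=1$. The first formula
follows from proposition \ref{prop:pfister}, because by \eqref{eq:monomial}
$$\psi(c;b)\cong\qf1\perp q\bigl((b_1,\dots,b_{m-1},cb_m),\,x_1\cdots x_m\bigr).$$
For the second, we have to apply $e_3$ to the Witt class of
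$\sum_i\pf{b_i}\otimes[1,c]$. In the Witt ring of bilinear forms,
$\prod_i(1+\pf{b_i})=\qf{b_1\cdots b_m}=1$. Hence $\sum_i\pf{b_i}$ is congruent to
$\sum_{i<j}\pf{b_i,b_j}$ modulo $I^3$, and the formula follows.
\end{ex}

\section{The invariants of $\Spin_n$}\label{sec:comp}

For $2\le n\le6$ the group $\Spin_n$ is one of $\Gm$, $\mathbf{SL}_2$,
$\mathbf{SL}_2^2$, $\mathbf{Sp}_4$, $\mathbf{SL}_4$. Its torsors over fields are
trivial, and its invariants are constant.

\subsection{The odd case}

\begin{prop}\label{prop:additive}
Let $a$ be a normalised invariant of $\Spin_{2m+1}$ with $a'=0$. For each
$b\in K^m$, the map $P\mapsto a(\qf1\perp q(b,P))$ is additive. If $a$ vanishes
on all the forms $\psi(c;b)$, then $a=0$.
\end{prop}

\begin{proof}
Call the map $A$, and let $P,P'\in R_b$. By lemma \ref{lem:forms},
$$\alpha(t)=A(tP+P')-A(tP)$$
is a class on $\aff^1_K$. Choose $s_i\in K_s$ with
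$b_is_i^2+s_i=(\partial_iP')^2$. Replacing $Y_i$ by $Y_i+s_iX_i$ shows that
$q(b,tP+P')\cong q(b,tP)$ over $K_s(t)$, so $\alpha$ dies there. Lemma
\ref{lem:homotopy} gives $\alpha(1)=\alpha(0)$. As $q(b,0)$ is hyperbolic we have
$A(0)=0$, and additivity follows.

Every admissible form is some $\qf1\perp q(b,P)$ with all $b_i\ne0$. By
additivity, $a$ is determined by its values for $P=px^S$ with $p\ne0$. By
\eqref{eq:monomial} and the isometry $\qf1\perp\hyp\cong\qf1\perp[1,c]$, the form
is then one of the forms $\psi$, with $c=p^2b^S$.
\end{proof}

\begin{thm}\label{thm:odd}
For $m\ge4$, the $\K$-module $\Inv(\Spin_{2m+1})_\norm$ is free on $e_3$, $f_m$,
$g_{m+1}$. For $m=3$ it is free on $e_3=f_3$ and $g_4$.
\end{thm}

\begin{proof}
Let $a$ be a normalised invariant. Until step 3 we assume that $a'=0$.

\smallskip
\noindent{\em Step 1.} Let $\Lambda$ be the exterior algebra over $\F_2$ on
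$\beta_1,\dots,\beta_m$, and let $\Lambda_m=\Lambda/(\sigma_1)$. This is the
exterior algebra on $\beta_1,\dots,\beta_{m-1}$. As a function of
$c,b_1,\dots,b_{m-1}$, the class $a(\psi(c;b))$ is an invariant of
$\Z/2\times\Mu_2^{m-1}$ which vanishes for $c=0$. By (5),
$$a(\psi(c;b))=[c)F$$
for a unique $F\in\K\otimes\Lambda_m$. By uniqueness, $F$ is fixed by the
symmetric group on $m$ letters.

Multiplication by $\sigma_1$ embeds $\Lambda_m^j$ equivariantly in
$\Lambda^{j+1}$, where the only nonzero fixed element is $\sigma_{j+1}$. So the
fixed subspace of $\Lambda_m^j$ has dimension at most $1$. We have
$\sigma_1\sigma_j=(j+1)\sigma_{j+1}$. If $j\le m-1$ is even, it follows that
$\sigma_j\ne0$ in $\Lambda_m$. If $j\le m-2$ is odd, then
$\sigma_1\sigma_{j+1}=\sigma_{j+2}\ne0$; so $\sigma_{j+1}$ is not a multiple of
$\sigma_1$, and the fixed subspace is zero. Hence
$$F=\lambda\,\beta_1\cdots\beta_{m-1}+
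\sum_{j\ \mathrm{even},\ j\le m-2}\lambda_j\sigma_j,\qquad
\lambda,\lambda_j\in\K.$$

\smallskip
\noindent{\em Step 2.} The form $\psi(c;1,\dots,1)$ is split, so $\lambda_0=0$.
Now let $j$ be even, with $4\le j\le m-2$. Put $S=\{1,2,3\}$ and
$T=\{4,\dots,m\}$, and take any $b$ with $b^S=b^T=1$. Additivity, applied to
$P=cx^S$ and $P'=cx^T$, gives
$$a(\psi(c^2;b))=a(\psi(c^2;b_1,b_2,b_3,1,\dots,1))+
a(\psi(c^2;1,1,1,b_4,\dots,b_m)).$$
Since $[c^2)=[c)$, it follows from (5) that the image of $F$ in
$\K\otimes\Lambda_3\otimes\Lambda_{m-3}$ has no component in bidegree $(2,j-2)$.
This component is $\lambda_j\,\sigma_2\otimes\sigma_{j-2}$. By step 1,
$\sigma_2\ne0$ in $\Lambda_3$ and $\sigma_{j-2}\ne0$ in $\Lambda_{m-3}$. Therefore
$\lambda_j=0$.

From \eqref{eq:psi} and proposition \ref{prop:additive} we get
$a=\lambda f_m+\lambda_2e_3$, the second term being absent when $m=3$. The same
formulae show that $e_3$ and $f_m$ are linearly independent over $\K$ when
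$m\ge4$. When $m=3$ they show that $e_3=f_3$, and that this invariant generates a
free module.

\smallskip
\noindent{\em Step 3.} We drop the assumption on $a'$. By lemma \ref{lem:forms},
the previous steps apply to $a'$, so $a'=\lambda f_m+\lambda_2e_3$, with
$\lambda_2=0$ if $m=3$. Both $a'$ and $f_m=g_{m+1}'$ vanish on isotropic forms. If
$m\ge4$, the form $\psi(c;b_1,b_2,b_1b_2,1,\dots,1)$ is isotropic, and $e_3$ takes
the value $[c)\beta_1\beta_2$ on it. So $\lambda_2=0$ in all cases.

Thus $a-\lambda g_{m+1}$ has derivative zero, and step 2 applies to it. Finally,
taking the derivative of a linear relation between our generators shows that the
coefficient of $g_{m+1}$ in it is zero.
\end{proof}

\subsection{End of the computation: the even case}\label{sub:even}

The group $\Spin_{2m}=\Spin(W)$ is a subgroup of $\Spin_{2m+1}$. It preserves the
decomposition of $N=R_0$ into the half-spin representations $N^+$ and $N^-$,
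spanned by the monomials of even and of odd degree. Recall that
$Q(u)=\sum_{S\not\ni m}u_Su_{S'}$. If $m$ is odd, $N^+$ and $N^-$ are totally
isotropic.

Suppose that $m\ge4$ is even. Then $Q=Q^+\perp Q^-$, where $Q^\pm$ is the
restriction of $Q$ to $N^\pm$. View $\Spin_{2m-1}$ as the stabilizer of the vector
$x_m+\partial_m\in W$. For $u_0,u_1$ not involving $x_m$, send $u_0+u_1x_m$ to
$u_0+u_1$. This linear map commutes with $x_i$ and $\partial_i$ for $i<m$, and
turns $x_m+\partial_m$ into the identity. It identifies each of $(N^\pm,Q^\pm)$
with the spin representation of $\Spin_{2m-1}$ and its spinor form.

In \S\ref{sub:exact}, choose $z$ so that it acts trivially on $N^+$. It then acts
on $N^-$ by the same character as on $W$. Any $\Spin_{2m}$-torsor can be written
$\zeta=t*\eta$, and
$$Q^+_\zeta\cong Q_\eta,\qquad Q^-_\zeta\cong tQ_\eta.$$
Thus $Q_\zeta^\pm\cong s_\pm\pi$ for one and the same $(m-1)$-fold Pfister form
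$\pi$. We put
$$f_{m-1}(\zeta)=e_{m-1}(\pi),\quad g_m^\pm(\zeta)=\{s_\pm\}f_{m-1}(\zeta),\quad
h_{m+1}(\zeta)=\{s_+,s_-\}f_{m-1}(\zeta).$$
These are well defined: $s_\pm$ is unique up to a similarity factor $s$ of $\pi$,
and $\{s\}e_{m-1}(\pi)=0$ for such an $s$. By construction,
\begin{equation}\label{eq:j}
\begin{array}{ll}
j(f_{m-1})=f_{m-1},& j(g_m^+)=g_m,\\[2pt]
j(g_m^-)=g_m+\{t\}f_{m-1},\qquad & j(h_{m+1})=\{t\}g_m .
\end{array}
\end{equation}
Replacing $\zeta$ by $\zeta\cdot s$ multiplies both $s_+$ and $s_-$ by $s$, so
\begin{equation}\label{eq:der}
f_{m-1}'=0,\qquad (g_m^\pm)'=f_{m-1},\qquad h_{m+1}'=g_m^++g_m^-.
\end{equation}
For every $m$ we also have $j(e_3)=e_3$, because $tq\equiv q$ modulo $I_q^4$ when
$q\in I^3_q$.

\begin{thm}\label{thm:even}
For $m\ge4$, the $\K$-module $\Inv(\Spin_{2m})_\norm$ is free. If $m$ is even, a
basis is $e_3$, $f_{m-1}$, $g_m^+$, $g_m^-$, $h_{m+1}$, where $e_3=f_3$ is counted
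once when $m=4$. If $m\ge7$ is odd, a basis is $e_3$. If $m=5$, a basis is $e_3$,
$f_4$, where $f_4$ is defined by $j(f_4)=f_4+\{t\}e_3$.
\end{thm}

\begin{proof}
We compute the kernel of $r$ in theorem \ref{thm:exact}. Its source is known by
(5) and theorem \ref{thm:odd}.

\smallskip
\noindent{\em Step 1.} Let $m$ be even. By \eqref{eq:j}, the listed invariants are
linearly independent. The image under $j$ of their span, together with the
constants, has the complement
$$\{t\}H^*(k)\oplus\K\{t\}e_3\quad(m\ge6),\qquad \{t\}H^*(k)\quad(m=4).$$
On this complement $r(\{t\}(y+\lambda e_3))=y+\lambda e_3$. So $r$ is injective
there; for $m\ge6$ one sees this by restricting further to $\Spin_7$. This proves
the theorem for even $m$.

\smallskip
\noindent{\em Step 2.} Let $m\ge5$ be odd. Let $\zeta$ be a
$\Spin_{2m-2}$-torsor, with $Q^\pm_\zeta\cong s_\pm\pi$. The torsor
$\eta=\eta(\zeta,\varepsilon+t\varepsilon')$ has the quadratic form
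$\qf1\perp t^{-1}q_\zeta$. So has the $\Spin_{2m-1}$-torsor induced by
$t^{-1}*\zeta$, the twist now being taken in $\Spin_{2m-2}$. The spinor form of
the latter torsor is $s_+\pi\perp t^{-1}s_-\pi$. As $f_{m-1}$ depends only on the
quadratic form,
$$f_{m-1}(\eta)=\{ts_+s_-\}f_{m-2}(\zeta).$$
From \eqref{eq:r} we obtain
\begin{equation}\label{eq:rf}
r(f_{m-1})=f_{m-2},\qquad r(\{t\}f_{m-1})=g^+_{m-1}+g^-_{m-1}.
\end{equation}

Let $D\subset\Inv(\Spin_{2m-2})$ be the kernel of the derivative. By step 1 and
\eqref{eq:der}, $D$ is spanned by the constants, $e_3$, $f_{m-2}$ and
$g^+_{m-1}+g^-_{m-1}$, and the quotient by $D$ is free on $g_{m-1}^+$ and $h_m$.
Thus $r$ maps
$$\{t\}H^*(k)\oplus\K\{t\}e_3\oplus\K f_{m-1}\oplus\K\{t\}f_{m-1}$$
onto $D$. For $m\ge7$ it does so bijectively. For $m=5$ we have $f_3=e_3$, and the
kernel is $\K(f_4+\{t\}e_3)$.

\smallskip
\noindent{\em Step 3.} It remains to consider $g_m$ and $\{t\}g_m$. We have
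$\eta(\xi\cdot s,v)=\eta(\xi,v)\cdot s$, so $j$ and $r$ commute with derivatives.
By \eqref{eq:rf} and \eqref{eq:der},
$$r(g_m)'=f_{m-2}=(g_{m-1}^+)',\qquad
r(\{t\}g_m)'=g^+_{m-1}+g^-_{m-1}=h_m'.$$
Hence $r$ maps $\K g_m\oplus\K\{t\}g_m$ bijectively onto $\Inv(\Spin_{2m-2})/D$.

We conclude that $r$ is surjective. Its kernel is $H^*(k)\oplus\K e_3$, with the
extra summand $\K(f_4+\{t\}e_3)$ when $m=5$.
\end{proof}

Note that $f_4'=0$ on $\Spin_{10}$, since $j(f_4)'=0$. The proof of theorem B is
complete, and the next statement completes that of theorem A.

\begin{coro}\label{coro:onto}
The map $r:\Inv(\Mu_2\times\Spin_{2m-1})\to\Inv(\Spin_{2m-2})$ is surjective for
all $m\ge2$ except $m=6$. For $m=6$ its cokernel is freely generated by $f_4$.
\end{coro}

\begin{proof}
For $m\le4$ the target consists of constants. The case of odd $m\ge5$ was settled
above. For even $m\ge6$, step 1 shows that the image is $H^*(k)\oplus\K e_3$, and
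we compare this with the theorem for $m-1$.
\end{proof}

\section{Quasi-split variants}\label{sec:qs}

\subsection{Descent along a quadratic extension}

Let $d\in k-\wp(k)$ and $L=k(\wp^{-1}d)$. Let $q_0=[1,d]\perp\hyp^{m-1}$ with
$m\ge2$, and $G=\Spin(q_0)$. By (6), the ideal
$$\N=\{\lambda\in\K:\ \lambda[d)=0\}$$
is the image of $\cores:\K(L)\to\K$.

The form $\qf1\perp q_0$ is split, so $G\subset\Spin_{2m+1}$. For $m\ge3$ we write
$e_3$, $\bar f_m$, $\bar g_{m+1}$ for the restrictions to $G$ of $e_3$, $f_m$,
$g_{m+1}$. Over $L$ the form $q_0$ is hyperbolic and its spinor norm is surjective.
Hence $G_L$ is conjugate under $\Spin_{2m+1}(L)$ to the subgroup $\Spin_{2m}$ of
\S\ref{sub:even}, and $\Inv(G_L)$ is given by theorem B. The description of $Q$ in
\S\ref{sub:even} shows that, over $L$,
\begin{equation}\label{eq:bar}
\begin{array}{lll}
\bar f_m=0,&\bar g_{m+1}=0&(m\textrm{ odd}),\\[2pt]
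\bar f_m=g_m^++g_m^-,\quad&\bar g_{m+1}=h_{m+1}\quad&(m\textrm{ even}).
\end{array}
\end{equation}

The generator $\iota$ of $\mathrm{Gal}(L/k)$ acts semilinearly on $\Inv(G_L)$. It
fixes $e_3$ and $f_{m-1}$, which depend only on the quadratic form. It interchanges
$N^+$ and $N^-$, so it interchanges $g_m^+$ and $g_m^-$ and fixes $h_{m+1}$.

\begin{thm}\label{thm:qs}
Consider the map $\Inv(G)_\norm\to\Inv(G_L)_\norm$.

{\rm(i)} If $m$ is even, it is injective. If $m$ is odd, its kernel is a free
$\K/\N$-module on $\bar f_m$ and $\bar g_{m+1}$.

{\rm(ii)} If $m=5$, or if $m\ge6$ is even, its image consists of the elements which
are fixed by $\iota$ and whose coefficient on $f_{m-1}$ lies in $\N$. For all other
$m$, the image consists of all the elements fixed by $\iota$.
\end{thm}

The condition in (ii) is parallel to the one which governs Serre's invariants
$b_\lambda$ of special orthogonal groups \cite{GMS}.

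\begin{proof}
\noindent{\em Step 1.} Let $a$ be in the kernel, and assume that $a'=0$. By lemmas
\ref{lem:homotopy} and \ref{lem:forms}, $a$ is constant on every admissible family
of forms over $K[t]$. We use such families to simplify an admissible form $q$ over
$K$. If $d\in\wp(K)$ then $a(q)=0$, so we assume otherwise.

Write $q=q(b,P)$. Its Arf invariant is represented by
$$\delta=\sum_ib_i(\partial_iP)^2=\Bigl(\sum_ix_i\partial_iP\Bigr)^2
=(P_{\mathrm{odd}})^2,$$
where $P_{\mathrm{odd}}$ is the part of odd degree, and $\delta\ne0$. Any polynomial
deformation of $(b,P)$ which preserves $\delta$ is admissible. Scaling the even part
to zero, we may assume that $P=P_{\mathrm{odd}}$.

For $i=1,\dots,m$ in turn, write $P=P_0+x_iP_1$ with $P_0,P_1$ not involving $x_i$.
Then $\delta=P_0^2+b_iP_1^2$, and the scalars $P_0^2$, $P_1^2$ do not depend on $b_i$.
If $P_1^2=0$, use the family $P_0+tx_iP_1$. Otherwise use the family
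$$tP_0+x_iP_1,\qquad b_i(t)=(\delta+t^2P_0^2)/P_1^2.$$
Passing from $t=1$ to $t=0$ deletes some monomials of $P$, and afterwards $x_i$
occurs in all of the remaining ones or in none. In the end $P$ is a single monomial.
By \eqref{eq:monomial}, we have shown that
$$a(q)=a\bigl(\varphi\otimes[1,d]\perp\hyp^{m-s}\bigr)$$
for some diagonal bilinear form $\varphi$ of odd dimension $s$ and determinant $1$.

\smallskip
\noindent{\em Step 2.} If $s<m$, the family
$\varphi\otimes[1,t+d]\perp[1,t]\perp\hyp^{m-s-1}$ is admissible. It joins the last
form, at $t=0$, to $q_0$, at $t=d$. So $a(q)=0$. For even $m$ this proves that $a=0$.

For odd $m$, we see that $a$ is determined by its values on the forms
$\qf{b_1,\dots,b_m}\otimes[1,d]$ with $b_1\cdots b_m=1$. These values define an
invariant of $\Mu_2^{m-1}$. If some $b_i$ is $1$, the form is
$[1,d]\perp\varphi'\otimes[1,d]$ with $\varphi'$ of even dimension and determinant
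$1$. The family $[1,d]\perp\varphi'\otimes[1,t]$ joins it to $q_0$, so $a$ vanishes on
it. By (5), our invariant of $\Mu_2^{m-1}$ is therefore $y\beta_1\cdots\beta_{m-1}$
for some $y\in H^*(k)$. This $y$ dies in $L$, so $y=\lambda[d)$ by (6).

By \eqref{eq:bar} and \eqref{eq:psi}, $\bar f_m$ is in the kernel and has $y=[d)$.
It follows that $a=\lambda\bar f_m$, and that $\lambda\bar f_m=0$ exactly when
$\lambda\in\N$. For such $\lambda$ we also have $\lambda\bar g_{m+1}=0$, since each
value of $\bar g_{m+1}$ is a multiple of the corresponding value of $\bar f_m$.

Now let $a$ be any element of the kernel. Then $a'$ is in the kernel too, and
$a''=0$. For even $m$ we get $a'=0$, and then $a=0$. For odd $m$ we get
$a'=\lambda\bar f_m$, and then $a-\lambda\bar g_{m+1}$ is a multiple of $\bar f_m$.
Taking derivatives shows that there are no further relations. This proves (i).

\smallskip
\noindent{\em Step 3.} For $m\le3$ there is nothing to prove in (ii), so let
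$m\ge4$. The image is fixed by $\iota$. It contains $e_3$, and $h_{m+1}$ when $m$ is
even, by \eqref{eq:bar}. It also contains $a+\iota a$ for each
$a\in\Inv(G_L)_\norm$, this being the image of the invariant
$\zeta\mapsto\cores_{K\otimes L/K}\,a(\zeta_{K\otimes L})$. In this way we obtain all
the elements $\lambda g_m^++\iota(\lambda)g_m^-$ with $\lambda\in\K(L)$, and all of
$\N f_{m-1}$. By (6) the fixed part of $\K(L)$ is $\K$.

What remains to be shown is this: if $m=5$ or $m\ge6$ is even, and if
$a_L=\lambda f_{m-1}$ with $\lambda\in\K$, then $\lambda\in\N$. Here $a'$ lies in the
kernel. By step 2 we may assume that $a'=0$, after subtracting a multiple of
$\bar g_6$ when $m=5$.

\smallskip
\noindent{\em Step 4.} Let $b_1,\dots,b_{m-2}\in K^\times$. For even $m$, put
$b_{m-1}=b_1b_2$ and $b_m=b_3\cdots b_{m-2}$, and let
$$\theta_t=\qf{b_1,b_2,b_{m-1}}\otimes[1,t]\perp
\qf{b_3,\dots,b_{m-2},b_m}\otimes[1,t+d].$$
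For $m=5$, let
$$\theta_t=\qf{b_1,b_1b_2}\otimes[1,t]\perp\qf{b_3,b_2b_3}\otimes[1,t+d]
\perp b_2[1,d].$$
Both families are admissible. We claim that
$f_{m-1}(\theta_t)=[t)\beta_1\cdots\beta_{m-2}$ over $K_s(t)$.

For even $m$, the form becomes $\qf{b_1,\dots,b_m}\otimes[1,t]$. A vector of norm
$b_m$ in the last block reduces it to
$\psi(t;b_1b_m,\dots,b_{m-1}b_m)$. By \eqref{eq:j} and \eqref{eq:psi},
$$f_{m-1}(\theta_t)=[t)\prod_{i\le m-2}(\beta_i+\beta_m)
=(m-3)\,[t)\beta_1\cdots\beta_{m-2},$$
and $m-3$ is odd. For $m=5$ the last block becomes hyperbolic. A vector of norm $1$ in
it reduces $\theta_t$ to $\psi(t;b_1,b_1b_2,b_3,b_2b_3)$, on which $f_4$ is
$[t)\beta_1\beta_2\beta_3$. The claim is proved.

Thus $a(\theta_t)-\lambda[t)\beta_1\cdots\beta_{m-2}$ is a class on $\aff^1_K$ which
dies in $K_s(t)$. By lemma \ref{lem:homotopy},
$$a(\theta_d)-a(\theta_0)=\lambda[d)\beta_1\cdots\beta_{m-2}.$$
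This is an identity between invariants of $\Mu_2^{m-2}$. The isometry class of
$\theta_0$ does not depend on $b_1$, and that of $\theta_d$ does not depend on $b_3$.
Comparing the coefficients of $\beta_1\cdots\beta_{m-2}$ gives $\lambda[d)=0$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of theorem C]
Over a perfect field, every form of dimension at least $3$ is isotropic and every
scalar is a square. So if $\Spin(q)$ is not split, $q$ is one of the forms $q_0$
above. Moreover $\K=\K(L)=\F_2$ and $\N=0$. By theorem \ref{thm:qs} and
\eqref{eq:bar}, a basis of $\Inv(G)_\norm$ is $e_3,\bar f_m,\bar g_{m+1}$ for $m\ge4$,
and $\bar f_3,\bar g_4$ for $m=3$; the module is zero for $m=2$. In each case this is
the image of our basis of $\Inv(\Spin_{2m+1})_\norm$.
\end{proof}

\begin{rmk}\label{rmk:twist}
Let $k$ be arbitrary, and let $q$ be a nondegenerate form of dimension at least $3$
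such that $C_0(q)$ is split over its centre. Then a scalar multiple of $q$ is
admissible for a split or quasi-split group $G$. Indeed, in even dimension the class
of $C(q)$ is $[d)\{s\}$ for some $s$, where $d$ is the Arf invariant, and $C(sq)$ is
split. In odd dimension, we scale $q$ so that it represents $1$ on the radical of
$\mathfrak b_q$. Thus $\Spin(q)$ is the twist of $G$ by a $G$-torsor over $k$. The two
groups have isomorphic functors of torsors, so $\Inv(\Spin(q))\cong\Inv(G)$.
\end{rmk}

\section{Other coefficients}\label{sec:coeff}

The invariants of a smooth group with values in $\K(-)$ are constant
\cite[\S3]{To1}. We finish by checking that, for the split groups, nothing is gained
from higher powers of $2$ either. By the Bloch--Gabber--Kato theorem (see
\cite[\S1]{To1}) and the coefficient sequences, $H^{j+1}(K)$ is the $2$-torsion
subgroup of $H^{j+1}(K,\Z/2^s(j))$.

\begin{prop2}
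For $n\ge2$, every normalised invariant of $\Spin_n$ with values in
$H^{j+1}(-,\Z/2^s(j))$ takes its values in $H^{j+1}(-)$.
\end{prop2}

\begin{proof}
We may assume that $n\ge7$. Call a torsor {\em small} if it is split by a separable
extension of degree at most $2$. Every torsor with form $\psi(c;b)$ is small. For odd
$n$, proposition \ref{prop:additive}, applied first to $a'$ and then to $a$, shows that
an invariant $a\in\Inv(\Spin_n)$ which vanishes on small torsors is zero. The same
follows for even $n$, because $j$ is injective and $t*\eta$ is small when $\eta$ is.

Suppose now that a normalised invariant $a$ with values in $H^{j+1}(-,\Z/2^s(j))$ has
order $2^i$ with $i\ge2$. By corestriction, $2a$ vanishes on small torsors. So
$2^{i-1}a$ is a nonzero element of $\Inv(\Spin_n)$ which vanishes on them, a
contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} K.~J. Becher and A.~Dolphin, {\em Totally decomposable quadratic
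pairs}, Math. Z. 284 (2016); arXiv:1512.01349.

\bibitem{BM} S.~Blinstein and A.~Merkurjev, {\em Cohomological invariants of
algebraic tori}, Algebra Number Theory 7 (2013), 1643--1684.

\bibitem{DQ} A.~Dolphin and A.~Qu\'eguiner-Mathieu, {\em The canonical quadratic
pair on a Clifford algebra and triality}, Israel J. Math. 242 (2021);
arXiv:1905.12526.

\bibitem{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, {\em The algebraic and
geometric theory of quadratic forms}, AMS Colloquium Publications 56, 2008.

\bibitem{Ga} S.~Garibaldi, {\em Cohomological invariants: exceptional groups and
spin groups}, Mem. Amer. Math. Soc. 200 (2009), no.~937.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev and J.-P. Serre, {\em Cohomological
invariants in Galois cohomology}, AMS University Lecture Series 28, 2003.

\bibitem{GN} S.~Garibaldi and D.~Nakano, {\em Bilinear and quadratic forms on
rational modules of split reductive groups}, Canad. J. Math. 68 (2016), 395--421.

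\bibitem{GS} M.~Gros and N.~Suwa, {\em La conjecture de Gersten pour les faisceaux
de Hodge--Witt logarithmique}, Duke Math. J. 57 (1988), 615--628.

\bibitem{Gu} P.~Guillot, {\em Geometric methods for cohomological invariants},
Doc. Math. 12 (2007), 521--545.

\bibitem{Iz} O.~Izhboldin, {\em On the cohomology groups of the field of rational
functions}, Amer. Math. Soc. Transl. Ser.~2, 174 (1996), 21--44.

\bibitem{Ka} K.~Kato, {\em Symmetric bilinear forms, quadratic forms and Milnor
$K$-theory in characteristic two}, Invent. Math. 66 (1982), 493--510.

\bibitem{Ri} S.~W. Rigby, {\em Galois cohomology of algebraic groups acting on the
tensor product of two composition algebras}, arXiv:2112.09677.

\bibitem{To1} B.~Totaro, {\em Cohomological invariants in positive characteristic},
Int. Math. Res. Not. (2022). Section numbers refer to arXiv:2003.08568.

\bibitem{To2} B.~Totaro, {\em Essential dimension of the spin groups in
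characteristic $2$}, Comment. Math. Helv. 94 (2019), 1--20.

\end{thebibliography}

\end{document}
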